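# Every set of spectral multiplicities is realized by a weakly mixing diffeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Danilenko asked which sets occur as the set of spectral multiplicities of a smooth ergodic transformation. We show that every nonempty $E\subset\mathbb N\cup\{\infty\}$ occurs. It is realized by a weakly mixing volume-preserving $C^\infty$ diffeomorphism of any compact connected manifold of dimension at least two with a nontrivial circle action, and by a real-analytic one on any torus of dimension at least two. In particular, this solves the spectral multiplicity problem for ergodic probability-preserving transformations.

## 1. Introduction

Let $T$ be an automorphism of a standard probability space $X$, and let $U_Tu=u\circ T$ be its Koopman operator on $L^2_0(X)=L^2(X)\ominus\mathbb C$. Write $\mathcal M(T)\subset\mathbb N\cup\{\infty\}$ for the set of essential values of the multiplicity function of $U_T$. Here $\mathbb N=\{1,2,\dots\}$.

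The *smooth spectral multiplicity problem* asks which sets equal $\mathcal M(f)$ for a smooth ergodic transformation $f$. It is posed in [D3, Section 10] and again in the introduction of [BK].

### Previous results

The sets $\{1\}$, $\{\infty\}$ and $\{1,\infty\}$ have classical algebraic realizations. The main further smooth results are the following.

- Blanchard and Lemańczyk [BL] treated sets that contain $1$ and are closed under least common multiples. Kwiatkowski and Lemańczyk [KwL] realized every finite set containing $1$ by an ergodic analytic diffeomorphism of some finite-dimensional torus.
- Kunde [Ku] realized $\{2\}$ by Cartesian squares of $C^\infty$ diffeomorphisms. Banerjee and Kunde [BK] did so in the analytic category on tori.

A recent preprint [O1] constructs a diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum, for which the multiplicity set is $\{1\}$. Another [O2] constructs a zero-entropy ergodic system with no smooth positive-volume model, so smooth realization is not automatic.

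Even without smoothness, only special families of sets were known to occur. They include:

- sets containing $1$ [KwL], containing $2$ [KaL, D2], or containing $\infty$ [R2];
- singletons [Ag], and the sets $nF$ with $1\in F$ [D1];
- the sets $\{p,q,pq\}$, $\{p,q,r,pq,pr,qr,pqr\}$, and so on [R1, S];
- certain sets arising from Cartesian powers and Gaussian systems (see [D3]).

To our knowledge, it was not known whether any ergodic automorphism has $\mathcal M(T)=\{3,4\}$, or whether any ergodic volume-preserving diffeomorphism has $\mathcal M(f)=\{3\}$.

### The new result

Put $\mathbb T=\mathbb R/\mathbb Z$. We work in either of two settings.

**Smooth setting.** $M$ is a compact connected manifold of dimension $d\ge2$, possibly with boundary. It carries an effective smooth circle action $(R_t)_{t\in\mathbb T}$ preserving a probability measure $\mu$ with smooth positive density. We let $\mathscr D=\mathrm{Diff}^\infty(M,\mu)$, with the $C^\infty$ topology.

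**Analytic setting.** $M=\mathbb T^d$ with $d\ge2$, $\mu$ is Lebesgue measure, and $R_t$ translates the first coordinate by $t$. We let $\mathscr D$ be the group of $\mu$-preserving diffeomorphisms of $\mathbb T^d$ that extend to biholomorphisms of $\mathbb C^d/\mathbb Z^d$. Its topology is locally uniform convergence of the extensions and their inverses.

In both settings $\mathscr D$ is a Polish group. Let $\mathscr A$ be the closure in $\mathscr D$ of $\{HR_tH^{-1}:H\in\mathscr D,\ t\in\mathbb T\}$.

**Theorem A.** *In either setting, let $E\subset\mathbb N\cup\{\infty\}$ be nonempty. There is a weakly mixing $f\in\mathscr A$ such that $\mathcal M(f^j)=E$ for every integer $j\neq0$. Such $f$ are dense in $\mathscr A$.*

Thus every $E$ occurs for area-preserving $C^\infty$ maps of the disc and the sphere, and for area-preserving real-analytic maps of $\mathbb T^2$. Forgetting smoothness gives a complete answer to problem (Pr1) of [D3].

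**Corollary B.** *Every nonempty subset of $\mathbb N\cup\{\infty\}$ equals $\mathcal M(T)$ for some weakly mixing probability-preserving automorphism $T$.*

### Method

We start from the scheme of Solomko [S], which follows Ryzhikov [R1]. One takes a product of systems with homogeneous spectra of multiplicities $m_1,m_2,\dots$. A Baire category argument makes their multiplicity-free parts jointly cyclic, and the multiplicities of the product can then be read off. For two factors,
$$L^2_0(Z\times Z')=L_0^2(Z)\ \oplus\ L^2_0(Z')\ \oplus\ \big(L^2_0(Z)\otimes L^2_0(Z')\big),$$
and the last summand produces the extra value $m_1m_2$.

We replace the direct product by a skew product. The motion in $Z'$ depends on the point of $Z$, but stays in a group whose representation on $L^2_0(Z')$ is an $m_2$-fold multiple. The last two summands then merge into a single block. This block keeps the $m_2$-fold symmetry of the fibre and loses the $m_1$-fold symmetry of the base. Katok and Lemańczyk [KaL] broke a symmetry of the base in a related way, for Cartesian squares.

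Our fibre groups are increasing unions of tori. This supplies enough circle actions to combine the Baire argument with the Anosov–Katok method [AK].

**Conventions.** We write $e(t)=e^{2\pi it}$. The group $\mathrm{Aut}(X)$ carries the weak topology, that is, strong convergence of Koopman operators. It is a Polish group. Null sets are ignored.

## 2. The fibres

For $n\ge0$ let $C_n=\mathbb T^{2^n}$ and $\Lambda_n=\mathbb Z^{2^n}$. Identify $C_n$ with $C_n\times\{0\}\subset C_n\times C_n=C_{n+1}$, and similarly for $\Lambda_n$. Put $C=\bigcup_nC_n$.

Fix $m\in\mathbb N\cup\{\infty\}$. We construct an action of $C$ whose representation on $L^2_0$ is an $m$-fold multiple. It is an explicit substitute for the generic actions with homogeneous spectrum used in [Ag, S].

- If $m<\infty$, let $K=\frac1m\mathbb Z/\mathbb Z$, $\Omega=\{0,\dots,m-1\}$ and $\ell_n=m$.
- If $m=\infty$, let $K=\mathbb T$, $\Omega=\mathbb Z$ and $\ell_n=n+1$.

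In both cases the characters of $K$ are $\kappa\mapsto e(\omega\kappa)$ with $\omega\in\Omega$, and $|\Omega|=m$. Also $1/\ell_n\in K$. A fixed $\omega\in\Omega\setminus\{0\}$ is not divisible by $\ell_n$ once $n$ is large.

Cut $C_n$ into the slabs
$$I_{n,j}=\Big\{y\in C_n:\ \tfrac{j}{2\ell_n}\le y_1<\tfrac{j+1}{2\ell_n}\Big\},\qquad 0\le j<2\ell_n .$$
Let $\varepsilon_n=2^{-n-2}$. Choose $N_n\in\mathbb N$ so large that the partial Fourier sums $S_{n,j}$ of $1_{I_{n,j}}$, taken over the frequencies $\|r\|_\infty<N_n/2$, satisfy
$$\sum_j\|1_{I_{n,j}}-S_{n,j}\|_2\le\varepsilon_n .$$

Give $Z_n=C_n\times K$ its Haar probability measure. Define $p_n:Z_{n+1}=C_n\times C_n\times K\to Z_n$ by
$$p_n(x,y,\kappa)=\big(x+jN_ny,\ \kappa+j/\ell_n\big)\qquad\text{for }y\in I_{n,j}.$$
This Borel map preserves measure and commutes with translations by $C_n$.

Let $Z$ be the inverse limit of the $Z_n$. It is a nonatomic standard probability space. Write $(x_n(z),\kappa_n(z))$ for the image of $z\in Z$ in $Z_n$. An element $c\in C_n$ acts on $Z$ by
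$$x_l(c\cdot z)=x_l(z)+c,\qquad \kappa_l(c\cdot z)=\kappa_l(z)\qquad(l\ge n),\tag{1}$$
the lower coordinates being determined by the maps $p_l$. This defines a measure-preserving Borel action of $C$.

For $\chi\in\Lambda_n$ and $\omega\in\Omega$ put
$$\varphi^\omega_{n,\chi}(z)=e\big(\chi\cdot x_n(z)+\omega\kappa_n(z)\big).$$
For fixed $n$ these functions form an orthonormal basis of $L^2(Z_n)\subset L^2(Z)$. Define
$$\mathcal H^\omega_n=\overline{\mathrm{span}}\{\varphi^\omega_{n,\chi}:\chi\in\Lambda_n\setminus\{0\}\},\qquad \mathcal H^\omega=\overline{\textstyle\bigcup_n\mathcal H_n^\omega}.$$

**Lemma 1.**

(a) *The spaces $\mathcal H^\omega_n$ increase with $n$, each $\mathcal H^\omega$ is $C$-invariant, and $L^2_0(Z)=\bigoplus_{\omega\in\Omega}\mathcal H^\omega$.*

(b) *For each $\omega$ there is a unitary operator $W:\mathcal H^0\to\mathcal H^\omega$ with $WU_c=U_cW$ for all $c\in C$.*

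(c) *If $n\ge l$, $\psi\in\Lambda_l\setminus\{0\}$ and $\chi\in\Lambda_n$, then $|\langle\varphi^0_{l,\psi},\varphi^0_{n,\chi}\rangle|\le(3/4)^{n-l}$.*

*Proof.* By the definition of $p_n$,
$$\varphi^\omega_{n,\chi}=\sum_{r\in\Lambda_n}a^\omega_{n,\chi}(r)\,\varphi^\omega_{n+1,(\chi,r)},\tag{2}$$
where $a^\omega_{n,\chi}$ is the sequence of Fourier coefficients of
$$y\longmapsto\sum_j e(\omega j/\ell_n)\,e(jN_n\chi\cdot y)\,1_{I_{n,j}}(y).$$

Suppose $\chi\ne0$. Replacing each $1_{I_{n,j}}$ by $S_{n,j}$ changes the coefficient sequence by at most $\varepsilon_n$ in $\ell^2$. After this replacement the summands have disjoint sets of frequencies, because the points $jN_n\chi$ are at sup-distance at least $N_n$ from one another. The moduli of the modified coefficients are therefore independent of $\omega$, and they are at most $1/(2\ell_n)\le1/2$. Hence
$$\big\|\,|a^\omega_{n,\chi}|-|a^0_{n,\chi}|\,\big\|_{\ell^2}\le2\varepsilon_n,\qquad \sup_r|a^\omega_{n,\chi}(r)|\le\tfrac34\qquad(\chi\ne0).\tag{3}$$

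(a) Formula (2) gives $\mathcal H_n^\omega\subset\mathcal H^\omega_{n+1}$. Since $\mathcal H^\omega_n$ is $C_n$-invariant, $\mathcal H^\omega$ is $C$-invariant. The spaces $\mathcal H^\omega$ are orthogonal to each other and to the constants, since this holds at every level $n$.

We have $\varphi^0_{n,0}=1$, so it remains to show that $\varphi^\omega_{n,0}\in\mathcal H^\omega$ when $\omega\neq0$. By (2),
$$\varphi^\omega_{n,0}\in a^\omega_{n,0}(0)\,\varphi^\omega_{n+1,0}+\mathcal H^\omega_{n+1},\qquad a^\omega_{n,0}(0)=\frac1{2\ell_n}\sum_{j=0}^{2\ell_n-1}e(\omega j/\ell_n).$$
The last sum vanishes for all large $n$. Iterating the inclusion finitely many times proves the claim.

(b) Write $a^\omega_{n,\chi}(r)=|a^\omega_{n,\chi}(r)|\,s^\omega_{n,\chi}(r)$ with $|s^\omega_{n,\chi}(r)|=1$. Define unimodular functions $\lambda_n$ on $\Lambda_n$ by
$$\lambda_0\equiv1,\qquad\lambda_{n+1}(\chi,r)=\lambda_n(\chi)\,s^\omega_{n,\chi}(r)/s^0_{n,\chi}(r).$$
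Let $W_n:\mathcal H^0_n\to\mathcal H_n^\omega$ be the unitary operator with $W_n\varphi^0_{n,\chi}=\lambda_n(\chi)\varphi^\omega_{n,\chi}$. It intertwines the action of $C_n$. For $\chi\ne0$, formula (2) gives
$$(W_{n+1}-W_n)\varphi^0_{n,\chi}=\lambda_n(\chi)\sum_r s^\omega_{n,\chi}(r)\big(|a^0_{n,\chi}(r)|-|a^\omega_{n,\chi}(r)|\big)\varphi^\omega_{n+1,(\chi,r)}.$$
These vectors are orthogonal for distinct $\chi$, and they have norm at most $2\varepsilon_n$ by (3). Thus $W_{n+1}-W_n$ has norm at most $2\varepsilon_n$ on $\mathcal H^0_n$.

It follows that $W_n$ converges on $\bigcup_l\mathcal H^0_l$. The limit extends to an isometry $W:\mathcal H^0\to\mathcal H^\omega$ intertwining $C$, and $W-W_n$ has norm at most $2^{-n}$ on $\mathcal H_n^0$. For $u\in\mathcal H^\omega_l$ and $n\ge l$ we get $\|WW_n^{-1}u-u\|\le2^{-n}\|u\|$. So the range of $W$ is dense, and $W$ is unitary.

(c) By (2), the inner product vanishes unless $\psi$ is an initial segment of $\chi$. In that case it is a product of $n-l$ coefficients $a^0_{i,\chi'}(r)$ with $\chi'\neq0$. Apply (3). ∎

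## 3. A group of skew products

Fix a nonempty set $E$ and a sequence $(m_k)_{k\ge1}$ whose set of values is $E$. Repetitions are allowed. Let $Z^{(k)}$, $K^{(k)}$, $\Omega^{(k)}$ be the objects of Section 2 for $m=m_k$. With product measures, put
$$X=\prod_{k\ge1}Z^{(k)},\qquad X_k=Z^{(1)}\times\dots\times Z^{(k)},$$
where $X_0$ is a point.

Let $G_0$ consist of the maps $g:X\to X$ of the form
$$(gz)_k=c_k(z_1,\dots,z_{k-1})\cdot z_k\qquad(k\ge1),\tag{4}$$
where, for some $n$, each $c_k:X_{k-1}\to C_n$ is Borel and $c_k=0$ for $k>n$. These maps preserve measure by Fubini's theorem. They form a group, the inverse being computed one coordinate at a time. Let $G$ be the closure of $G_0$ in $\mathrm{Aut}(X)$.

By Lemma 1(a) and martingale convergence,
$$L^2_0(X)=\bigoplus_{k\ge1}\ \bigoplus_{\omega\in\Omega^{(k)}}\mathcal V^\omega_k,\qquad\text{where}\quad \mathcal V_k^\omega=L^2(X_{k-1})\otimes\mathcal H^\omega(Z^{(k)}).$$
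We keep one summand for each $k$ and put
$$\mathcal V=\bigoplus_{k\ge1}\mathcal V^0_k .$$

**Lemma 2.** *For every $T\in G$, the space $\mathcal V$ reduces $U_T$. If $U_T|_{\mathcal V}$ has simple spectrum and no eigenvalues, then $T$ is weakly mixing and $\mathcal M(T)=E$.*

*Proof.* Regard $u\in\mathcal V_k^\omega$ as a function from $X_{k-1}$ to $\mathcal H^\omega(Z^{(k)})$. Let $g$ be given by (4), and let $\bar g$ be the induced map of $X_{k-1}$. Then
$$(U_gu)(\zeta)=U_{c_k(\zeta)}\,u(\bar g\zeta).$$
So $U_g$ preserves each $\mathcal V_k^\omega$. Moreover, the unitary operator $I\otimes W:\mathcal V^0_k\to\mathcal V^\omega_k$ from Lemma 1(b), which does not depend on $g$, intertwines the restrictions of $U_g$.

Both statements pass to strong limits, so they hold for $T$ and $T^{-1}$. Hence $U_T$ is unitarily equivalent to the direct sum over $k$ of $m_k$ copies of $U_T|_{\mathcal V_k^0}$.

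Under the hypothesis, $U_T$ therefore has no eigenvalues on $L^2_0(X)$, which is weak mixing. The spaces $\mathcal V_k^0$ are nonzero. Since their sum has simple spectrum, each has simple spectrum, and their maximal spectral types $\sigma_k$ are mutually singular. The multiplicity function of $U_T$ thus equals $m_k$ at $\sigma_k$-almost every point. ∎

For a finite set $\mathcal F\subset\mathcal V$ and $\varepsilon>0$, let $O(\mathcal F,\varepsilon)$ be the set of $T\in G$ with the following two properties.

- **(O1)** There are $\xi\in\mathcal V$ and polynomials $p_u$ such that $\|p_u(U_T)\xi-u\|<\varepsilon$ for all $u\in\mathcal F$.
- **(O2)** For each $u\in\mathcal F$, every atom of the spectral measure $\sigma_{u,T}$ has mass less than $\varepsilon^2$.

Fix a dense sequence $(u_i)$ in $\mathcal V$ and put $O_s=O(\{u_1,\dots,u_s\},1/s)$. The next lemma is a standard criterion in the style of Katok and Stepin [KS].

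**Lemma 3.** *The sets $O(\mathcal F,\varepsilon)$ are open in $G$. Every $T\in\bigcap_sO_s$ is weakly mixing and has $\mathcal M(T)=E$.*

*Proof.* Condition (O1) is clearly open. For (O2), suppose $T_i\to T$ and $\sigma_{u,T_i}(\{\lambda_i\})\ge\varepsilon^2$. Pass to a subsequence with $\lambda_i\to\lambda$. Since $\sigma_{u,T_i}\to\sigma_{u,T}$ weakly, each closed neighbourhood of $\lambda$ has $\sigma_{u,T}$-measure at least $\varepsilon^2$. Hence $\sigma_{u,T}(\{\lambda\})\ge\varepsilon^2$, and so (O2) is open.

Let $T\in\bigcap_sO_s$. By (O2), every $u_i$ has continuous spectral measure. Thus $U_T|_{\mathcal V}$ has no eigenvalues.

Suppose its spectrum is not simple. Then some reducing subspace of $\mathcal V$ can be identified with $L^2(\sigma;\mathbb C^2)$, where $\sigma$ is a probability measure and $U_T$ acts as multiplication by the variable $\lambda$. Let $\eta_1,\eta_2$ be the constant functions equal to the standard basis vectors.

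For $\xi\in\mathcal V$ with projection $\xi'$ to this subspace, the projection of $p(U_T)\xi$ is $p(\lambda)\xi'(\lambda)$. The squared distances from the two basis vectors to any line through $0$ in $\mathbb C^2$ add up to $1$. Therefore
$$\|p_1(U_T)\xi-\eta_1\|^2+\|p_2(U_T)\xi-\eta_2\|^2\ge1$$
for all $\xi,p_1,p_2$. This contradicts (O1) for large $s$, since $(u_i)$ is dense. Now apply Lemma 2. ∎

## 4. Splitting eigenvalues along circle actions

Let $v\in\Lambda_n$ have first coordinate $1$. Define a circle action on $X$ by
$$\Phi^v_t(z_1,z_2,z_3,\dots)=\big((tv)\cdot z_1,\ z_2,\ z_3,\dots\big),\qquad t\in\mathbb T .$$
A circle action is *admissible* if it has the form $\Phi_t=g\Phi^v_tg^{-1}$ for some such $n,v$ and some $g\in G_0$. By the *standard action* we mean translation in the first coordinate of $\mathbb T\times[0,1]$, with Lebesgue measure.

**Lemma 4.** *Every admissible action is measurably isomorphic to the standard action.*

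*Proof.* It suffices to treat $\Phi^v$ with $v\in\Lambda_n$. Let $\tau_n(z)$ be the first coordinate of $x_n(z_1)$. By (1),
$$\tau_n(\Phi^v_tz)=\tau_n(z)+t.\tag{5}$$
The map $z\mapsto(\tau_n(z),\Phi^v_{-\tau_n(z)}z)$ identifies $X$ with $\mathbb T\times\tau_n^{-1}(0)$, and the action becomes translation of the first coordinate. By invariance, the measure becomes the product of Haar measure and a measure on $\tau_n^{-1}(0)$. The latter has no atoms, because the distribution of $z_2$ has none. ∎

The following proposition is the main step.

**Proposition 5.** *Let $\Phi$ be admissible, $q\in\mathbb N$, $\mathcal F\subset\mathcal V$ finite, and $\varepsilon>0$. There is an admissible action $\Phi'$ such that $\Phi'_{1/q}=\Phi_{1/q}$ and $\Phi'_t\in O(\mathcal F,\varepsilon)$ for all but finitely many $t\in\mathbb T$.*

*Proof.* For $g\in G_0$, the operator $U_g$ preserves $\mathcal V$. Hence $gTg^{-1}\in O(\mathcal F,\varepsilon)$ if and only if $T\in O(U_g\mathcal F,\varepsilon)$. We may therefore assume $\Phi=\Phi^v$.

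**Step 1: a finite orthonormal family.** For $u\in\mathcal V$ let
$$\beta_n(u)=\sup\big|\langle u,\,b\otimes\varphi^0_{n,\chi}\rangle\big| .$$
The supremum is over $k\ge1$, unit vectors $b\in L^2(X_{k-1})$ and $\chi\in\Lambda_n\setminus\{0\}$, with $\varphi^0_{n,\chi}$ regarded as a function on $Z^{(k)}$.

Each $\beta_n$ is a seminorm bounded by the norm. By Lemma 1(c), $\beta_n(u)\to0$ when $u=b'\otimes\varphi^0_{l,\psi}$ with $\psi\ne0$. Such vectors span a dense subspace of $\mathcal V$, so $\beta_n(u)\to0$ for all $u\in\mathcal V$.

The subspaces
$$\mathcal V_{[n]}=\bigoplus_{k\le n}L^2\big(Z^{(1)}_n\times\dots\times Z_n^{(k-1)}\big)\otimes\mathcal H^0_n(Z^{(k)})$$
increase and have dense union in $\mathcal V$. Fix $n\ge1$ so large that $v\in\Lambda_n$ and
$$\beta_n(u)<\varepsilon/2,\qquad\mathrm{dist}(u,\mathcal V_{[n]})<\varepsilon/2\qquad(u\in\mathcal F).$$

Suppose we are given, for each $i<n$, a finite Borel partition $\mathcal P_i$ of $K^{(i)}$ into sets of positive measure. A *label* is a tuple
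$$\gamma=(k;\ P_1,\dots,P_{k-1};\ \chi_1,\dots,\chi_k)$$
with $1\le k\le n$, $P_i\in\mathcal P_i$, $\chi_i\in\Lambda_n$ and $\chi_k\neq0$. Let $b_\gamma\in\mathcal V^0_k$ be the $L^2$-normalization of the function
$$\prod_{i\le k}e\big(\chi_i\cdot x_n(z_i)\big)\ \prod_{i<k}1_{P_i}\big(\kappa_n(z_i)\big).$$
The $b_\gamma$ are orthonormal. Any given vector of $\mathcal V_{[n]}$ is approximated arbitrarily well by their linear combinations once the partitions are fine enough. So we can fix the partitions and a finite set $\mathcal B$ of labels such that, for all $u\in\mathcal F$,
$$\mathrm{dist}\big(u,\mathrm{span}\{b_\gamma:\gamma\in\mathcal B\}\big)<\varepsilon/2,\qquad\max_{\gamma\in\mathcal B}|\langle u,b_\gamma\rangle|<\varepsilon/2.\tag{6}$$
The second inequality follows from $\beta_n(u)<\varepsilon/2$.

**Step 2: velocities.** Introduce an independent vector variable $w_i(P_1,\dots,P_{i-1})\in\mathbb R^{2^n}$ for each $i\le n$ and each tuple in $\mathcal P_1\times\dots\times\mathcal P_{i-1}$. For $i=1$ there is a single variable $w_1$. To a label $\gamma$ attach the linear form
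$$L_\gamma(w)=\sum_{i=1}^k\chi_i\cdot w_i(P_1,\dots,P_{i-1}).$$

The form determines the label. Indeed, since $\chi_k\neq0$, the number $k$ is the largest index of a variable that occurs in $L_\gamma$. That variable determines $P_1,\dots,P_{k-1}$, and the coefficients then determine $\chi_1,\dots,\chi_k$.

Let $\Pi$ be the affine hyperplane on which the first coordinate of $w_1$ equals $1$. It spans the whole space, so no nonzero linear form vanishes identically on it. Hence the product of the forms $L_\gamma-L_{\gamma'}$, over distinct $\gamma,\gamma'\in\mathcal B$, is a nonzero polynomial on $\Pi$. A nonzero polynomial cannot vanish on a product of infinite arithmetic progressions. So there is an integer point $w\in\Pi$ such that
$$w_1\equiv v\pmod q,\qquad w_i(P_1,\dots,P_{i-1})\equiv0\pmod q\quad(i\ge2),\tag{7}$$
and the integers $L_\gamma(w)$, $\gamma\in\mathcal B$, are pairwise distinct.

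**Step 3: the new action.** For $z\in X$ put $w_i[z]=w_i(P_1,\dots,P_{i-1})$, where $P_l$ is the cell of $\mathcal P_l$ containing $\kappa_n(z_l)$. This vector depends only on $z_1,\dots,z_{i-1}$. By (1), it is unchanged when coordinates of $z$ are moved by elements of $C_n$. Therefore
$$(\Phi'_tz)_i=(t\,w_i[z])\cdot z_i\quad(i\le n),\qquad(\Phi'_tz)_i=z_i\quad(i>n)$$
defines a circle action. By (7), $\Phi'_{1/q}=\Phi^v_{1/q}$.

Define $g\in G_0$ by $(gz)_i=(\tau_n(z)\,w_i[z])\cdot z_i$ for $2\le i\le n$, and $(gz)_i=z_i$ otherwise. Applying (5) to $w_1$ gives $g\Phi^{w_1}_t=\Phi'_tg$. Hence $\Phi'$ is admissible.

**Step 4: verification.** By construction,
$$b_\gamma\circ\Phi'_t=e\big(tL_\gamma(w)\big)\,b_\gamma .$$
For all but finitely many $t$, these eigenvalues are pairwise distinct for $\gamma\in\mathcal B$. Fix such a $t$.

Put $\xi=\sum_{\gamma\in\mathcal B}b_\gamma$. By Lagrange interpolation, every linear combination of these $b_\gamma$ has the form $p(U_{\Phi'_t})\xi$. Together with (6), this gives (O1).

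For $u\in\mathcal F$, write $u=u'+u''$ with $u'=\sum_{\gamma\in\mathcal B}\langle u,b_\gamma\rangle b_\gamma$. The projection of $u'$ to any eigenspace of $U_{\Phi'_t}$ consists of at most one term of this sum, so its norm is less than $\varepsilon/2$. Also $\|u''\|<\varepsilon/2$. Thus the projection of $u$ to any eigenspace has norm less than $\varepsilon$, which is (O2). ∎

## 5. Approximation of measurable conjugacies

We now turn to the manifold. Let $M_0$ be the set of interior points of $M$ with trivial stabilizer under $R$. The action is effective and $\mathbb T$ is abelian, so $M_0$ is the union of the principal orbits in the interior.

By the principal orbit theorem [Br, Theorem IV.3.1], $M_0$ is open and dense and $M_0/\mathbb T$ is connected. Since $\mathbb T$ is connected, so is $M_0$. Its complement lies in the union of $\partial M$ and the fixed-point sets of the $R_t$ with $t\neq0$ rational. These are unions of submanifolds of positive codimension, so $\mu(M_0)=1$.

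The circle bundle $M_0\to M_0/\mathbb T$ has a Borel section, and every orbit is null because $d\ge2$. Hence $R$ is measurably isomorphic to the standard action. Lemma 4 now gives:

> $(*)$ For every admissible $\Phi$ there is a measure space isomorphism $\psi:X\to M$ with $\psi\Phi_t\psi^{-1}=R_t$ for all $t$.

The next proposition is a form of the approximation principle behind [AK]. Its analytic case uses block-slide maps, as in [BK]. We give a proof of the form we need.

**Proposition 6.** *Let $q\in\mathbb N$ and $\rho=R_{1/q}$. Every $g\in\mathrm{Aut}(M,\mu)$ commuting with $\rho$ is a weak limit of elements of $\mathscr D$ commuting with $\rho$.*

*Proof.* Let $\Gamma$ be the weak closure of $\{h\in\mathscr D:h\rho=\rho h\}$. It is a closed subgroup of $\mathrm{Aut}(M,\mu)$. Call a set $A$ *separated* if $A,\rho A,\dots,\rho^{q-1}A$ are pairwise disjoint, and write $[A]$ for their union.

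In the smooth setting, a *box* is a separated open subset of $M_0$, identified with an open Euclidean cube by a chart that carries $\mu$ to Lebesgue measure. Such charts exist locally: in any chart, replace the first coordinate by the integral of the density in that coordinate. In the analytic setting, a box is an open coordinate cube of side $1/(2q)$ with vertices in $\frac1{4q}\mathbb Z^d$. In both settings the boxes cover $M_0$.

For a box $Q$ and $a\in\mathrm{Aut}(Q)$, let $\tilde a$ equal $\rho^ia\rho^{-i}$ on $\rho^iQ$ and the identity off $[Q]$. The map $a\mapsto\tilde a$ is a continuous homomorphism.

**Step 1: $\tilde a\in\Gamma$ for every $a\in\mathrm{Aut}(Q)$.**

By Halmos's weak approximation theorem [H], $a$ is a weak limit of maps that permute, by translations, the cells of finer and finer dyadic subdivisions of $Q$. (The statement for a cube follows from that for an interval by interleaving binary digits.)

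*Smooth setting.* For measure-preserving maps, convergence in measure implies weak convergence. Since the cell diameters tend to zero, it suffices to do the following for each cell permutation $\pi$: find a compactly supported volume-preserving diffeomorphism of $Q$ that sends each cell $D$ into $\pi D$, apart from a set of arbitrarily small measure. Errors add under composition, so we may assume that $\pi$ transposes two cells with a common face.

Write the union of the two cells as $A\times B$. Here $A=[-a_1,a_1]\times[-a_2,a_2]$, $B$ is a cube of dimension $d-2$, and $(x,y)\mapsto(-x,y)$ exchanges the cells. For a large integer $p$ put
$$F(x)=\big((x_1/a_1)^{2p}+(x_2/a_2)^{2p}\big)^{1/p}.$$
The set $\{F<1\}\subset A$ fills as large a proportion of $A$ as we wish.

The Hamiltonian flow $\phi_t$ of $F$ on $\mathbb R^2\setminus\{0\}$ runs along the closed level curves of $F$. It commutes with $x\mapsto cx$ for every real $c\ne0$, because $F(cx)=c^2F(x)$. So all its orbits have the same period $2t_0$, and $\phi_{t_0}(x)=-x$.

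Take $\eta\in C_c^\infty((0,1)\times\mathrm{int}\,B)$ equal to $1$ on a large compact subset, and consider
$$(x,y)\longmapsto\big(\phi_{t_0\eta(F(x),y)}(x),\ y\big).$$
This diffeomorphism is the identity near $x=0$ and near the boundary of $A\times B$. For fixed $y$ it is the time-one map of a Hamiltonian that is a function of $F$, so it preserves volume. It equals $(-x,y)$ off a set of arbitrarily small measure, as required.

*Analytic setting.* A *shear* adds to one coordinate a bounded, measurable, $\rho$-invariant real function of the other coordinates. Replacing this function by its symmetric partial Fourier sums gives elements of $\mathscr D$ that commute with $\rho$ and converge in measure to the shear. Hence all shears lie in $\Gamma$.

Extend a nontrivial dyadic subdivision of $Q$ to a grid on $\mathbb T^d$. The map $\rho$ permutes the cells of this grid. Let $D,D',D''$ be cells of $Q$, with $D'$ adjacent to $D$ in direction $1$ and $D''$ adjacent to $D$ in a direction $j\ge2$. Consider two shears:

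- $s_1$ slides the row through $D$ in direction $1$ by one cell, taking $D$ to $D'$;
- $s_2$ slides the $q$ rows through the cells $\rho^iD$ in direction $j$ by one cell, taking $\rho^iD$ to $\rho^iD''$.

The only cells moved by both shears are the $\rho^iD$. Let $\vartheta=\widetilde{(D\,D')}$. Then $s_1$ and $\vartheta$ agree on all cells moved by $s_2$, so $s_1s_2s_1^{-1}=\vartheta s_2\vartheta$. Consequently
$$s_1s_2s_1^{-1}s_2^{-1}=\vartheta\,(s_2\vartheta s_2^{-1})=\widetilde{(D\,D')}\ \widetilde{(D''\,D')}.$$
Thus $\Gamma$ contains the extension of a 3-cycle on $\{D,D',D''\}$.

Any two adjacent cells of $Q$ lie in such a triple. A transitive permutation group generated by 3-cycles is the alternating group, so $\Gamma$ contains $\tilde\pi$ for every even cell permutation $\pi$. Every cell permutation becomes even after one more dyadic subdivision. This completes Step 1.

**Step 2: swaps.** Let $A,B$ be separated measurable sets with $[A]\cap[B]=\emptyset$, and let $\phi:A\to B$ be a measure-preserving isomorphism. Let $s_\phi$ be the involution that commutes with $\rho$, equals $\phi$ on $A$, and is the identity off $[A]\cup[B]$. We claim that $s_\phi\in\Gamma$.

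If $A$ is partitioned into countably many pieces, $s_\phi$ is the limit of finite products of the swaps associated with the pieces. So we may assume that each of $A$ and $B$ lies in a box. Since $M_0$ is connected, there are boxes $Q_0,\dots,Q_r$ with $A\subset Q_0$, $B\subset Q_r$ and $Q_{i-1}\cap Q_i\ne\emptyset$. Subdividing $A$ again, we may assume that
$$(r+2)\,q\,\mu(A)<\mu(Q_{i-1}\cap Q_i)\qquad(1\le i\le r).$$

Put $A_0=A$ and $A_{r+1}=B$. For $1\le i\le r$, successively choose $A_i\subset Q_{i-1}\cap Q_i$ of measure $\mu(A)$ so that $[A_0],\dots,[A_{r+1}]$ are pairwise disjoint. Choose isomorphisms $\phi_i:A_i\to A_{i+1}$ with $\phi_r\cdots\phi_0=\phi$. Since $A_i\cup A_{i+1}\subset Q_i$, Step 1 gives $s_{\phi_i}\in\Gamma$. Finally,
$$s_\phi=(s_{\phi_r}\cdots s_{\phi_1})\,s_{\phi_0}\,(s_{\phi_r}\cdots s_{\phi_1})^{-1}\in\Gamma .$$

**Step 3: general $g$.** Let $\Delta$ be a measurable fundamental domain for $\rho$. Let $\mathcal P$ consist of the $\rho$-translates of the cells of a finite partition of $\Delta$. Any finite family of measurable sets is measurable with respect to some such $\mathcal P$. It therefore suffices, given $L\ge2$, to find $g'\in\Gamma$ with $\mu(g'P\,\triangle\,gP)\le1/L$ for all $P\in\mathcal P$.

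The group $\langle\rho\rangle$ permutes the atoms of $\mathcal P\vee g\mathcal P$ freely. So we can split $M$ into $\rho$-invariant sets $Y_1,\dots,Y_L$, each containing the fraction $1/L$ of every atom. For each $i<L$ choose isomorphisms
$$\Delta\cap Y_i\xrightarrow{\ \phi\ }\Delta\cap Y_L\xrightarrow{\ \phi'\ }g\Delta\cap Y_i$$
whose composition maps $P\cap Y_i$ onto $gP\cap Y_i$ for every cell $P\subset\Delta$.

By Step 2, $g_i=s_{\phi'}s_\phi$ lies in $\Gamma$. It preserves $Y_i$ and $Y_L$ and is the identity elsewhere. By equivariance it maps $P\cap Y_i$ onto $gP\cap Y_i$ for all $P\in\mathcal P$. Hence $g'=g_1\cdots g_{L-1}$ satisfies $g'P\,\triangle\,gP\subset Y_L$, and $\mu(Y_L)=1/L$. ∎

## 6. Proof of Theorem A

We apply Baire's theorem to the abstract transformation, the diffeomorphism and the isomorphism between them simultaneously.

Let $\mathrm{Iso}$ be the set of measure space isomorphisms $X\to M$. Composition with the inverse of a fixed one identifies $\mathrm{Iso}$ with $\mathrm{Aut}(M,\mu)$ and makes it a Polish space. Let $\mathcal S_0\subset G\times\mathscr D\times\mathrm{Iso}$ consist of the triples
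$$\big(\Phi_\alpha,\ HR_\alpha H^{-1},\ \theta\big)$$
in which $\alpha\in\mathbb T$ is rational, $\Phi$ is admissible, $H\in\mathscr D$, and
$$\theta\,\Phi_t\,\theta^{-1}=HR_tH^{-1}\qquad\text{for all }t\in\mathbb T.\tag{8}$$

Let $\mathcal S$ be the closure of $\mathcal S_0$. It is a Polish space. The inclusion $\mathscr D\to\mathrm{Aut}(M,\mu)$ is continuous, and so are the group operations. Hence
$$\theta T\theta^{-1}=f\qquad\text{for all }(T,f,\theta)\in\mathcal S.\tag{9}$$

For any admissible $\Phi$ and any $H\in\mathscr D$, we can satisfy (8) by taking $\theta=H\psi$ with $\psi$ from $(*)$. So $\mathcal S$ is nonempty, and its projection to $\mathscr D$ is a dense subset of $\mathscr A$.

For $s\in\mathbb N$ and $j\in\mathbb Z\setminus\{0\}$ put
$$\mathcal U_{s,j}=\{(T,f,\theta)\in\mathcal S:\ T^j\in O_s\}.$$
This set is open in $\mathcal S$ by Lemma 3.

**Claim.** *$\mathcal U_{s,j}$ is dense in $\mathcal S$.*

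It suffices to approximate a point of $\mathcal S_0$, given by data $\Phi,H,\theta$ and $\alpha=p/q$. Proposition 5 provides an admissible $\Phi'$ with $\Phi'_{1/q}=\Phi_{1/q}$ and with $\Phi'_t\in O_s$ for all but finitely many $t$. By $(*)$, choose $\psi\in\mathrm{Iso}$ such that $\psi\Phi'_t\psi^{-1}=R_t$ for all $t$. Put
$$g=H^{-1}\theta\psi^{-1}\in\mathrm{Aut}(M,\mu).$$
By (8),
$$gR_{1/q}g^{-1}=H^{-1}\theta\,\Phi'_{1/q}\,\theta^{-1}H=H^{-1}\theta\,\Phi_{1/q}\,\theta^{-1}H=R_{1/q}.$$

By Proposition 6, there is $h\in\mathscr D$ commuting with $R_{1/q}$ and as weakly close to $g$ as we wish. Put $H'=Hh$ and $\theta'=H'\psi$. Then $\theta'$ is as close as we wish to $Hg\psi=\theta$, and (8) holds exactly for $\Phi',H',\theta'$.

With $h$ now fixed, consider the continuous curve
$$t\longmapsto\big(\Phi'_t,\ H'R_tH'^{-1},\ \theta'\big).$$
It lies in $\mathcal S_0$ for rational $t$, and hence in $\mathcal S$ for all $t$. Since $\Phi'_\alpha=\Phi_\alpha$ and $h$ commutes with $R_\alpha$, its value at $t=\alpha$ is
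$$\big(\Phi_\alpha,\ HR_\alpha H^{-1},\ \theta'\big).$$
For all but finitely many $t$ we have $(\Phi'_t)^j=\Phi'_{jt}\in O_s$. Taking such a $t$ close to $\alpha$ proves the claim.

By Baire's theorem, $\bigcap_{s,j}\mathcal U_{s,j}$ is dense in $\mathcal S$. Let $(T,f,\theta)$ belong to this intersection. By Lemma 3, $T$ is weakly mixing and $\mathcal M(T^j)=E$ for all $j\ne0$. By (9), $f$ is measurably isomorphic to $T$, so it has the same properties. The projection of a dense subset of $\mathcal S$ is dense in $\mathscr A$, which gives the density statement. This proves Theorem A, and with it Corollary B. ∎

**Remark.** Triples with $f$ periodic are dense in $\mathcal S$, so for a generic triple $f$ is rigid. The construction therefore does not give mixing realizations. It also does not address manifolds without a circle action.
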